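\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Mbar}{\overline M}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\CT}{CT}

\title{Kontsevich cycles on the compactified\\ moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Arbarello and Cornalba that every Witten--Kontsevich cycle on Kontsevich's compactification of moduli space is the image of a tautological class on the Deligne--Mumford compactification. We give this class in closed form, including all boundary terms. Modulo the boundary the conjecture is due to Igusa and Mondello, with coefficients determined by recursions. There our formula reduces to an explicit exponential in the Miller--Morita--Mumford classes.
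\end{abstract}

\section*{Introduction}

Strebel differentials identify the moduli space $M_{g,n}$, $n\ge1$, with the space of metric ribbon graphs having $n$ faces of prescribed perimeters. Let $\nu=(\nu_1,\dots,\nu_\ell)$ be a partition. The graphs with vertices of valence $2\nu_1+3,\dots,2\nu_\ell+3$, all other vertices being trivalent, form an oriented cycle $W_\nu$ of codimension $2|\nu|$. These are the \emph{Kontsevich cycles}, and those with $\ell=1$ are the \emph{Witten cycles}. They close up in Kontsevich's compactification $K_{g,n}$, which is a singular quotient
\[
 \alpha\colon \Mbar_{g,n}\to K_{g,n}
\]
of the Deligne--Mumford space. Witten and Kontsevich \cite{K} conjectured that they can be expressed by the Miller--Morita--Mumford classes $\kappa_k$. We use the $\kappa_k$ of \cite{AC}, and we identify rational cohomology with homology on $\Mbar_{g,n}$.

On the open moduli space this is known. Penner \cite{P} treated $W_1$. The main theorem of Igusa \cite{I1} is that
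\begin{equation}\label{eq:igusa}
 W_k=\frac{(2k+2)!}{(k+1)!}\,\kappa_k\qquad\text{on }M_{g,n}
\end{equation}
for all $k$. (His adjusted class is $(-1)^{k+1}\kappa_k$, and his orientations differ accordingly.) He deduced that each $W_\nu$ is a polynomial in the $\kappa_k$ and found its leading term. Mondello \cite{M} proved the same results independently. The remaining coefficients are determined recursively in \cite{I2,IK,M}.

The precise conjecture of Arbarello and Cornalba \cite[\S2]{AC} concerns the compactification. It says that
\begin{equation}\label{eq:AC}
 W_\nu=\alpha_*(P_\nu+\beta_\nu)\qquad\text{in }H_*(K_{g,n};\QQ).
\end{equation}
Here $P_\nu$ is a polynomial in the $\kappa_k$ whose leading term is prescribed, and $\beta_\nu$ is a combination of push-forwards, from boundary strata, of monomials in $\kappa$ classes and in the $\psi$ classes at the nodes. They proved $W_1=\alpha_*(12\kappa_1-\delta)$ for $n>1$. For several other $\nu$ they used a theorem of Di Francesco, Itzykson and Zuber \cite{DIZ} to find classes with the correct intersection numbers against monomials in $\psi_1,\dots,\psi_n$. Mondello's theorems hold modulo the boundary or, in refined forms, modulo part of it. He also discusses lifting the cycles to $\Mbar_{g,n}$; see \cite{B} as well. As far as we know, \eqref{eq:AC} has remained open in general.

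In this paper we prove \eqref{eq:AC} for all $g,n,\nu$ and compute every term. Let $s_k$ be a variable of degree $k\ge1$. Put $s^\nu=\prod s_{\nu_i}$, and let $\aut\nu$ be the product of the factorials of the multiplicities in $\nu$. Define $\sigma_k\in\QQ[s]$ by
\begin{equation}\label{eq:sigma}
 \exp\Big(-\sum_{k\ge1}\sigma_ku^k\Big)
 =\sum_\nu(-1)^{\ell(\nu)}\frac{(2|\nu|+\ell(\nu)+1)!}{(|\nu|+1)!\,\aut\nu}\,s^\nu u^{|\nu|}.
\end{equation}

A \emph{diagram} $\Delta$ is a connected bipartite graph with white and black vertices, a genus at each vertex, and legs $1,\dots,n$ on the white vertices. The genera and the first Betti number add up to $g$. White vertices must be stable, and no black vertex has genus $0$ and valence $1$. The map
\[
 \xi_\Delta\colon\prod_{v\text{ white}}\Mbar_{g(v),n(v)}\to\Mbar_{g,n}
\]
attaches a fixed $b$-pointed stable curve of genus $h$ at each black vertex of genus $h$ and valence $b$. If $(h,b)=(0,2)$ it just makes a node. Each edge $e$ gives a class $\psi_e$ at its white end.

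\begin{thm}\label{thm:main}
There are polynomials $c_{h;d_1,\dots,d_b}\in\QQ[s]$, homogeneous of degree $3h-3+2b+\sum d_i$, such that for all $g$ and $n\geq1$ with $2g-2+n>0$,
\begin{equation}\label{eq:main}
 \sum_\nu s^\nu W_\nu=\alpha_*\bigg(e^{\sum_k\sigma_k\kappa_k}
 \sum_\Delta\frac1{|\Aut\Delta|}\,\xi_{\Delta*}
 \prod_{v\text{ \rm black}}\ \sum_d c_{h(v);d}\prod_{e\ni v}\psi_e^{d_e}\bigg)
\end{equation}
in $H_*(K_{g,n};\QQ)[s]$. They are the Taylor coefficients of the logarithm of the explicit series \eqref{eq:D} below. In particular, if $\rho(\la)$ is the power series solution of $\la=\rho+\sum_k2^ks_k\rho^{2k+1}$, then the coefficients at the nodes are
\begin{equation}\label{eq:node}
 c_{0;d,d'}=\frac{(2d+1)!!\,(2d'+1)!!}{4}\,[\la^{2d+1}\mu^{2d'+1}]
 \log\frac{(\rho(\la)-\rho(\mu))(\la+\mu)}{(\rho(\la)+\rho(\mu))(\la-\mu)} .
\end{equation}
\end{thm}

The class of a point of $\Mbar_{h,b}$ is a rational multiple of $\psi_1^{3h-3+b}$. So the boundary terms of \eqref{eq:main} have the form required in \eqref{eq:AC}. Since $\sigma_k=\frac{(2k+2)!}{(k+1)!}s_k+(\text{products})$, the leading term is also the conjectured one. This gives the following.

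\begin{cor}
The Arbarello--Cornalba conjecture \eqref{eq:AC} holds for all $g,n,\nu$. On $M_{g,n}$ the Kontsevich cycles are given by
\[
 \sum_\nu s^\nu W_\nu=\exp\sum_{k\ge1}\sigma_k\kappa_k .
\]
\end{cor}

The part of this formula which is linear in $s$ is \eqref{eq:igusa}.

Outline of the paper: Section 1 recalls the cell complex of stable graphs. In Section 2 we shrink some of the faces to points, an idea we take from Mondello \cite{M}. We show that, with all boundary terms retained, a monomial in $\psi$ classes becomes a cycle of odd graphs whose coefficients are products of local integrals. We never evaluate these integrals directly. Instead, Section 3 identifies them with matrix entries of the isomorphism of Di Francesco, Itzykson and Zuber. Section 4 glues the resulting cycles and proves that a formula of the shape \eqref{eq:main} exists. Section 5 calculates its coefficients.

\section{Stable graphs}

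This section contains only definitions and known results.

\subsection{The cell complex}

Let $I\neq\emptyset$ and $J$ be disjoint finite sets. A \emph{stable graph} of type $(g,I,J)$ is a ribbon graph $H$, possibly disconnected but without isolated vertices, with faces labelled bijectively by $I$. It comes with a partition of its vertices into \emph{clusters}, a genus $h\ge0$ for each cluster, and an assignment of each label in $J$ to a cluster. A cluster is \emph{plain} if it has genus $0$, one vertex and no label. There are two requirements.
\begin{enumerate}
\item Plain clusters have valence at least $3$.
\item Fill in the faces and, for each cluster, replace discs around its $b$ vertices by a connected surface of genus $h$ with $b$ boundary circles. The result is connected of genus $g$.
\end{enumerate}
The graph is \emph{ordinary} if all clusters are plain, and \emph{odd} if all valences are odd. A cluster of genus $h$ with valences $2k_1+1,\dots,2k_b+1$ has \emph{type} $(h;k)$.

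Let $Y$ be the space of metric stable graphs of the types $(g,I\cup J',J\setminus J')$, $J'\subseteq J$. Its cells are orthants of edge lengths, modulo automorphisms. When a set of edges shrinks to length zero, each connected piece merges with the clusters it meets to form one cluster. This cluster receives the labels of the faces which have disappeared.

By Kontsevich and Looijenga \cite{K,L} (see also \cite[\S\S1--2]{M} and \cite{Z}), Strebel differentials give a proper quotient map
\[
 \Mbar_{g,I\cup J}\times\RR_{>0}^I\times\RR_{\ge0}^J\to Y .
\]
The image of $(C,p,q)$ remembers the perimeters $(p,q)$ and the pointed normalizations of those components of $C$ which carry a point of positive perimeter. Of the rest of $C$ it remembers only the topological data recorded by the clusters.

Write $Y(p,q)$ for the subspace with perimeters $(p,q)$. Fix $p$ \emph{generic}, meaning that its coordinates are linearly independent over $\QQ$. Put $K_{g,I,J}=Y(p,0)$ and let $\alpha\colon\Mbar_{g,I\cup J}\to K_{g,I,J}$ be the quotient map. For $J=\emptyset$ this space is $K_{g,n}$. Replacing the perimeters by $(p,0)$, with $C$ unchanged, defines a continuous retraction
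\[
 r\colon Y\to K_{g,I,J}.
\]

\subsection{Forms and orientations}

A \emph{form} on an open subset of $Y$ is a family of smooth forms on the closed cells, compatible with faces and automorphisms. Such forms admit partitions of unity and satisfy the Poincar\'e lemma, so they compute real cohomology; see \cite[\S5]{Z}. If the face $i$ has perimeter $p_i$ and sides of lengths $l_1,l_2,\dots$ in cyclic order, put
\[
 \omega_i=\sum_{a<b}d(l_a/p_i)\wedge d(l_b/p_i).
\]
For a graph $H$, let $C_H(p)$ be the closed polytope of edge lengths with perimeters $p$. Let $T_H$ be the kernel of the perimeter map. On $T_H$ we have the constant form $\Omega=\sum_{\rm faces}\sum_{a<b}dl_a\wedge dl_b=\sum p_i^2\omega_i$. We use the following results of Kontsevich \cite[\S\S2--3 and Appendix C]{K}; see also \cite{AC,Z}.
\begin{enumerate}
\item[(K1)] Where $p_i>0$, the form $\omega_i$ is closed, and its class pulls back to $\psi_i$.
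\item[(K2)] If $H$ is odd, the perimeter map is onto and $\Omega$ is nondegenerate on $T_H$. We orient $C_H(p)$ by $\Omega$. If $H$ has $m$ vertices, then
\[
 \int_{\RR_{>0}^I}e^{-\sum\la_ip_i}\Big(\int_{C_H(p)}e^{\Omega/2}\Big)dp=2^{m/2}\prod_{e}\frac1{\la_e+\la'_e},
\]
where $\la_e,\la_e'$ belong to the faces on the two sides of the edge $e$.
\item[(K3)] For generic positive perimeters, the fundamental class of the moduli space maps to $\sum_G[C_G]/|\Aut G|$, summed over ordinary trivalent graphs.
\end{enumerate}
By definition $W_\nu=\sum_H[C_H(p)]/|\Aut H|$, summed over the ordinary graphs with the valences prescribed by $\nu$.

\section{Shrinking faces}

In this section we compute $\alpha_*\psi^d$, where $\psi^d=\prod_{j\in J}\psi_j^{d_j}$, by letting the perimeters of the faces in $J$ tend to zero. Two points need care. Graphs with even vertices appear in the limit and must cancel. Also, the maps which forget marked points do not descend to the spaces $K_{g,I,J}$.

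\subsection{Patches}

Let $G$ be an ordinary trivalent graph with faces $I\cup J$. Call the faces in $J$ \emph{small}. Let $S$ be the set of edges which border a small face, and put $H=G/S$. Assume that the perimeter map of $H$ is onto $\RR^I$. Then $H$ is a stable graph of type $(g,I,J)$. Its unlabelled clusters are plain and trivalent, and its labelled clusters correspond to the components of $S$.

Each component of $S$, with the other half-edges at its vertices as legs, is a \emph{patch}. By this we mean a connected trivalent ribbon graph with legs and with a nonempty set $B$ of labelled small faces, such that every edge and vertex lies on a small face, and the legs lie in the remaining \emph{outer} faces, at least one in each. The outer faces correspond to the vertices of the cluster. Conversely, inserting into each labelled cluster of such an $H$ a patch with the same genus, labels and legs gives a unique $G$.

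Let $T_S$ be the kernel of the perimeter map $\RR^S\to\RR^J$. It is a direct sum over the patches, and there is an exact sequence
\begin{equation}\label{eq:exact}
 0\to T_H\to T_G\to T_S\to0 .
\end{equation}
By Euler's formula, a patch of genus $h$ with $b$ outer faces and $m$ legs contributes
\begin{equation}\label{eq:dim}
 m+6h-6+3b+2|B|
\end{equation}
to the dimension of $T_S$.

\subsection{Orientations}

By \eqref{eq:exact}, the symplectic orientation of $T_G$ is an orientation of $T_H\oplus T_S$.

\begin{lem}\label{lem:or}
{\rm(a)} If $H$ is odd, this is the product of the symplectic orientation of $T_H$ and of orientations of the summands of $T_S$. Each summand is even dimensional, and its orientation depends only on its patch.

{\rm(b)} Suppose that $x$ is an even vertex of $H$. Let $G'$ be obtained from $G$ by rotating, by one step, the identification of the half-edges at $x$ with the legs of the patch. Then $G$ and $G'$ give opposite orientations of $T_H\oplus T_S$.
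\end{lem}

\begin{proof}
We first write down Kontsevich's Poisson structure. Let $\zeta=\sum\zeta_e\,dl_e$. Since $G$ is trivalent, there is a unique function $\gamma$ on its corners such that the two corners adjacent to any half-edge of $e$ have sum $2\zeta_e$. To a side running from the corner $c$ to the corner $c'$ assign the number $\gamma(c')-\gamma(c)$. The two sides of an edge get the same number, and the sum around a face is zero. This defines a vector $X_\zeta\in T_G$. On $T_G$ we have
\[
 \iota_{X_\zeta}\Omega=\sum_{\rm sides}(\gamma(c)+\gamma(c'))\,dl=4\zeta .
\]
If $\zeta$ is supported on $S$, then $\gamma$ vanishes off the patches, and on each patch it is determined by that patch and the restriction of $\zeta$. So the bracket $\{\zeta,\zeta'\}=\zeta'(X_\zeta)$ on $T_S^*$ is a direct sum of brackets, each depending on one patch only. Let $N\subseteq T_S^*$ be its kernel.

The map $X$ identifies $T_S^*$ with $T_H^\perp$, and it identifies $N$ with the radical $T_H\cap T_H^\perp$. Write $T_G$ as the orthogonal sum of a complement of the radical in $T_H$, a complement of the radical in $T_H^\perp$, and a symplectic space in which the radical is Lagrangian. This shows that the orientation of $T_H\oplus T_S$ is determined by $\Omega|T_H$, the bracket, and the map $X\colon N\to T_H$. It also shows that composing this map with a reflection of $N$ reverses the orientation.

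The form $\Omega|T_H$ is the form $\Omega$ of the graph $H$. If $H$ is odd, then $N=0$ by (K2). We orient each summand of $T_S$ by the symplectic form inverse to its bracket, and (a) follows.

For (b), let $\zeta\in N$. Then $X_\zeta$ vanishes on $S$, so $\gamma$ is constant along each stretch of an outer face between consecutive legs. Thus $\gamma$ induces a function on the corners of $H$, and this function determines $X_\zeta$. It changes sign across each leg, because $\zeta$ is supported on $S$. Let $a(\zeta)$ be its value on one fixed stretch at $x$.

Since $x$ is even, we may also take $\gamma=\pm1$ alternately on the stretches at $x$ and $\gamma=0$ on all other corners of $G$. This comes from an element $\zeta_0\in N$, which we normalize by $a(\zeta_0)=1$. Passing to $G'$ changes neither $\Omega|T_H$ nor the bracket. It negates the induced function at the corners of $x$ and nowhere else. Hence it composes $X|N$ with the reflection $\zeta\mapsto\zeta-2a(\zeta)\zeta_0$.
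\end{proof}

Fix $q\in\RR_{>0}^J$ with $(p,q)$ generic. For $\emptyset\ne B\subseteq J$ and $k=(k_1,\dots,k_b)$, $b\ge1$, define
\[
 V^B_{h;k}=\sum_S\int_{C_S(q)}\prod_{j\in B}\omega_j^{d_j}.
\]
The sum is over patches $S$ of genus $h$ with small faces $B$ and with $b$ numbered outer faces, the $i$th having $2k_i+1$ legs, one of them distinguished. The polytope $C_S(q)$ consists of the edge lengths for which the small faces have perimeters $q_j$. It is oriented as in Lemma \ref{lem:or}(a). Patches with degenerate bracket do not occur in that case, and we omit them. For $b=0$ we put $V^B_{h;\emptyset}=\int_{\Mbar_{h,B}}\prod_{j\in B}\psi_j^{d_j}$. By \eqref{eq:dim}, in all cases $V^B_{h;k}=0$ unless
\begin{equation}\label{eq:hom}
 \sum_{j\in B}(2d_j+1)=\sum_{i=1}^b(2k_i+1)+3(2h-2+|B|+b).
\end{equation}

\subsection{The limit}

Let $F\subseteq J$ be such that $d_j\ge2$ for all $j\in F$. Let $\pi\colon\Mbar_{g,I\cup J}\to\Mbar_{g,I\cup J\setminus F}$ be the forgetful map, whose target we assume to be of stable type. Write $\bar H$ for $H$ with the labels in $F$ erased.

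\begin{prop}\label{prop:shrink}
In $H_*(K_{g,I,J\setminus F};\RR)$ we have
\[
 \alpha_*\pi_*\psi^d=\sum_H\frac{1}{|\Aut H|}\Big(\prod_{\text{\rm labelled clusters}}V^B_{h;k}\Big)[C_{\bar H}(p)].
\]
The sum is over the odd stable graphs $H$ of type $(g,I,J)$ whose unlabelled clusters are plain and trivalent. Here $B$ is the label set and $(h;k)$ is the type of a cluster. In every nonzero term $\bar H$ is stable.
\end{prop}

\begin{proof}
Put $\Psi=\prod_{j\in J}\omega_j^{d_j}$. We work in $Y(p,\e q)$, with $\e\to0$ through values for which $(p,\e q)$ is generic.

\emph{Step 1: the support of $\Psi$.}
Let $G$ be trivalent, with $C_G(p,\e q)\neq\emptyset$ for arbitrarily small $\e$, and let $H=G/S$. Then $C_H(p)\ne\emptyset$. Since $p$ is generic, the perimeter map of $H$ is onto and $C_H(p)$ meets the open orthant.

On $C_G$ the form $\Psi$ is a product of forms pulled back from the patches. So it vanishes unless \eqref{eq:dim} is at least $2\sum_{j\in B}d_j$ for each patch. If a labelled cluster becomes plain in $\bar H$, then $h=0$, $b=1$ and $B\subseteq F$. The inequality then gives $m\ge3+2|B|$. Hence $\Psi|C_G=0$ unless $\bar H$ is stable. The last assertion of the proposition follows in the same way.

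\emph{Step 2: the forgetful map.}
Let $\Sigma\subset\Mbar_{g,I\cup J}$ be the closed set of curves having a rational tail whose marked points are one point of $I$ and some points of $F$. These are exactly the curves for which $\pi$ contracts a component carrying a point of $I$. A curve $C$ lies in $\Sigma$ if and only if some component of the graph $H=\alpha(C)$ is a tree with at most one vertex whose cluster is not plain in $\bar H$. Thus $\Sigma$ is a union of fibres of $\alpha$.

On the complement of $\Sigma$, the point $\alpha\pi(C)$ depends only on $\alpha(C)$. So $\alpha\pi$ descends to a continuous map
\[
 f\colon O_0=K_{g,I,J}\setminus\alpha(\Sigma)\to K_{g,I,J\setminus F}.
\]
If $\bar H$ is stable, then the same is true for every face of $C_H(p)$, since contracting a tree of vertices of valence $\ge3$ gives a vertex of valence $\ge3$. Every tree with an edge has two leaves, so the closed cell $C_H(p)$ lies in $O_0$. On this cell $f$ just erases the labels in $F$.

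Let $O=r^{-1}(O_0)$, an open subset of $Y$. For small $\e$ the polytope $C_G(p,\e q)$ lies in any given neighbourhood of $C_H(p)$. By Step 1, the restriction of $\Psi$ to $Y(p,\e q)$ therefore has compact support in $O$.

\emph{Step 3: passage to the limit.}
Let $\varphi$ be a real cohomology class on $K_{g,I,J\setminus F}$, and let $\eta$ be a closed form on $O$ representing $(fr)^*\varphi$. On $\Mbar_{g,I\cup J}\setminus\Sigma$ the class of $\eta$ pulls back to the restriction of $\pi^*\alpha^*\varphi$. By (K1) and Step 2, $\Psi$ pulls back to a compactly supported class there, whose extension by zero is $\psi^d$. So (K3) gives, for small $\e$,
\begin{equation}\label{eq:eps}
 \int_{\Mbar_{g,I\cup J}}\pi^*\alpha^*\varphi\cdot\psi^d=\sum_G\frac1{|\Aut G|}\int_{C_G(p,\e q)}\eta\wedge\Psi .
\end{equation}

Write the lengths of the edges in $S$ as $\e u$, with $u\in C_S(q)$. Using a linear section of the perimeter map of $H$, write the other lengths as $l+\e Au$, where $l$ has perimeters $p$ on $H$ and $A$ is linear. In the coordinates $(l,u)$ the domain tends to $C_H(p)\times C_S(q)$. The form $\Psi$ depends only on $u$, and not on $\e$. The form $\eta$ tends uniformly to the pull-back of $\eta|C_H(p)$. Hence the term of $G$ tends to
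\[
 \pm\frac1{|\Aut G|}\int_{C_H(p)}\eta\int_{C_S(q)}\Psi .
\]

A patch with numbered legs has no automorphisms. So the sum over $G$, with weights $1/|\Aut G|$, is the sum over $H$, with weights $1/|\Aut H|$, of the sum over all insertions of patches. If $H$ has an even vertex, rotation at that vertex permutes the insertions and reverses the signs, by Lemma \ref{lem:or}(b). So the inner sum is zero. If $H$ is odd, Lemma \ref{lem:or}(a) shows that the inner sum is $\prod V^B_{h;k}\int_{C_H(p)}\eta$.

Thus the right side of \eqref{eq:eps} tends to the integral of $\eta$ over the chain
\[
 \sum_H|\Aut H|^{-1}\prod V^B_{h;k}\,[C_H(p)]
\]
in $O_0$. This computation of the limit applies to every form $\eta$ on $O$. For exact $\eta$ the right side of \eqref{eq:eps} vanishes by Stokes' theorem, so the chain is a cycle. By \eqref{eq:eps}, its image under $f$ is $\alpha_*\pi_*\psi^d$.
\end{proof}

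\section{The matrix model}

Di Francesco, Itzykson and Zuber \cite{DIZ} found an isomorphism between derivatives of Kontsevich's matrix integral and averages of odd traces. We give a construction of it by neutral fermions, in a form which we can invert later. Then we show that its matrix entries are given by the integrals $V^B_{h;k}$. For the relation of this model to Schur $Q$-functions and the BKP hierarchy, see \cite{MM,BW}.

\subsection{Neutral fermions}

Let $\Gamma=\QQ[\theta_1,\theta_3,\dots]$ be the ring of odd power sums, with $\deg\theta_r=r$. Throughout, the index $r$ is odd and positive. We use two rescalings of the generators:
\[
 y_k=\frac{\theta_{2k+1}}{2^k(2k+1)},\qquad z_d=\frac{2\,\theta_{2d+1}}{(2d+1)!!}.
\]
Define operators $\phi_a$ on $\Gamma$ by
\begin{equation}\label{eq:vertex}
 \sum_{a\in\mathbb Z}\phi_au^a=\exp\Big(2\sum_r\frac{\theta_ru^r}r\Big)\exp\Big(-\sum_ru^{-r}\frac{\partial}{\partial\theta_r}\Big).
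\end{equation}
We have $\phi_01=1$, and $\phi_a1=0$ for $a<0$. The Schur functions $Q_\mu=\phi_{\mu_1}\cdots\phi_{\mu_\ell}1$, for $\mu_1>\dots>\mu_\ell>0$, form a basis of $\Gamma$ \cite{J}.

For $f=\sum f_ax^a\in\QQ((x^{-1}))$ put $\phi[f]=\sum f_a\phi_a$, whatever the name of the variable. Then
\[
 \phi[f]\phi[g]+\phi[g]\phi[f]=2(f,g),\qquad (f,g)=\CT\, f(x)g(-x),
\]
where $\CT$ denotes the constant term. We say that an operator $A$ on $\Gamma$ \emph{acts by} $L$ if $[A,\phi[f]]=\phi[Lf]$ for all $f$. Multiplication by $\theta_r$ acts by $x^r$. The operator $\nabla_r=\frac r2\,\partial/\partial\theta_r$ acts by $x^{-r}$. The degree operator $E$ acts by $x\,\partial_x$.

Only constants are killed by all $\phi_a$ with $a<0$. Hence two operators acting by the same $L$ differ by a scalar. They are equal if they are homogeneous of the same nonzero degree.

\subsection{The isomorphism $\Phi$}

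Let $\langle f\rangle$ be the average of $f(\tr X,\tr X^3,\dots)$ over Hermitian matrices, for the normalized measure $e^{-\tr\Lambda X^2/2}dX$. Proposition (K$'$) of \cite{DIZ} says that $\langle Q_\mu\rangle=0$ if $\mu$ has an odd part, and that
\[
 \langle Q_{2\mu}\rangle=\prod_i(2\mu_i-1)!!\;Q_\mu(\Lambda^{-1}).
\]
Writing $\theta_r=\tr\Lambda^{-r}$ in the result, we get a linear map $\mathcal G\colon\Gamma\to\Gamma$ with
\begin{equation}\label{eq:G}
 \mathcal G\phi_{2a}=(2a-1)!!\,\phi_a\mathcal G\quad(a\in\mathbb Z),\qquad \mathcal G\phi_{r}=0 .
\end{equation}
Here the double factorial is extended to negative odd integers by its recursion.

Put $t_d=(2d-1)!!\tr\Lambda^{-2d-1}$ and $Z=\langle e^{y_1}\rangle$. By Kontsevich, $\log Z=\sum_g\mathcal F_g$ is the generating function of the intersection numbers $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g$. For $f\in\Gamma$, let $f(\partial)$ be the operator obtained by substituting $\partial/\partial t_d$ for $z_d$, or equivalently $\nabla_r$ for $\theta_r$.

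Let $L_0f=(f/x)'$, so that $L_0x^a=(a-1)x^{a-2}$. This operator is skew for $(\ ,\ )$. Consequently
\[
 B_r=\frac14\sum_a(-1)^a\phi[L_0^rx^a]\,\phi_{-a}
\]
acts by $L_0^r$. It has degree $-2r$, and the $B_r$ commute. The operator $(-\ad y_1)^rB_r/r!$ has degree $r$ and acts by $(x/2)^r$, so it equals $2^{-r}\theta_r$. Therefore
\[
 A_r=e^{-y_1}B_re^{y_1}=2^{-r}\theta_r+\text{terms of lower degree}
\]
are well defined commuting operators on $\Gamma$. They act by $L^r$, where $L=L_0+x/2$. Define
\[
 \Phi(f)=f(A_1,A_3,\dots)\,1 .
\]
This is a linear bijection of $\Gamma$ with $\Phi(1)=1$.

\begin{lem}\label{lem:DIZ}
For all $f\in\Gamma$ we have $f(\partial)Z=\langle e^{y_1}\Phi(f)\rangle$.
\end{lem}

\begin{proof}
It suffices to show that $M_r=\mathcal GB_r-\nabla_r\mathcal G$ is zero. Clearly $M_r1=0$. We have
\[
 L_0^rx^{2a}=\frac{(2a-1)!!}{(2a-2r-1)!!}\,x^{2a-2r},
\]
so \eqref{eq:G} gives $M_r\phi_{2a}=(2a-1)!!\,\phi_aM_r$. If $a$ is odd and positive, then $L_0^rx^a$ is zero or a multiple of a positive odd power of $x$. So \eqref{eq:G} gives $M_r\phi_a=0$. Hence $M_r$ kills every $Q_\mu$.
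\end{proof}

\begin{lem}\label{lem:inj}
The map $f\mapsto\langle e^{y_1}f\rangle$ is injective on $\Gamma$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:DIZ}, we must show that $f(\partial)Z\ne0$ for $f\neq0$. Give $t_d$ the degree $d-1$, so that $\mathcal F_g$ has degree $3g-3$. The part of lowest degree in $Z^{-1}\partial_{t_{d_1}}\cdots\partial_{t_{d_m}}Z$ is $\prod_j\partial_{t_{d_j}}\mathcal F_0$, of degree $-\sum(d_j+2)$. So it is enough to know that the series $\partial_{t_d}\mathcal F_0$ are algebraically independent. At $t=(t_0,0,0,\dots)$ their Jacobian matrix has entries
\[
 \partial_{t_a}\partial_{t_b}\mathcal F_0=\frac{t_0^{a+b+1}}{a!\,b!\,(a+b+1)} .
\]
Its leading principal minors are nonzero multiples of Hilbert determinants.
\end{proof}

\subsection{The local integrals}

For $\emptyset\neq B\subseteq J$ put
\[
 v_B=\sum_{h,b\ge0}\frac1{b!}\sum_{k_1,\dots,k_b}V^B_{h;k}\,y_{k_1}\cdots y_{k_b}.
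\]
By \eqref{eq:hom} this is a polynomial, and each coefficient comes from a single value of $h$.

\begin{prop}\label{prop:local}
We have
\[
 \Phi\Big(\prod_{j\in J}z_{d_j}\Big)=\sum_{J=B_1\sqcup\dots\sqcup B_m}v_{B_1}\cdots v_{B_m},
\]
summed over the set partitions of $J$. In particular, $V^B_{h;k}$ is rational, independent of $q$, and symmetric in the exponents $d_j$, $j\in B$.
\end{prop}

\begin{proof}
Take Proposition \ref{prop:shrink} with $F=\emptyset$ and pair it with the class of $\exp(\frac12\sum_{i\in I}p_i^2\omega_i)$. Take the Laplace transform in $p$, and sum each $\la_i$ over the eigenvalues of $\Lambda$. The transform of $p^{2d}/(2^dd!)$ is $(2d-1)!!\,\la^{-2d-1}$. So the left side, divided by $|I|!$ and summed over $g$ and $|I|$, gives $\prod_j\partial_{t_{d_j}}\log Z$. The term with $I=\emptyset$ is supplied by the numbers $V^J_{h;\emptyset}$.

On the right side, (K2) gives each graph the weight
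\[
 2^{m/2}\prod_e\frac1{\la_e+\la'_e}=\prod_{\rm vertices}2^{-k}\prod_e\frac2{\la_e+\la'_e},
\]
where $2k+1$ is the valence of the vertex. This is its weight in Wick's formula when each vertex of valence $2k+1$ is represented by $y_k$. Passing from connected to arbitrary stable graphs, we obtain
\[
 \prod_{j\in J}\partial_{t_{d_j}}Z=\Big\langle e^{y_1}\sum v_{B_1}\cdots v_{B_m}\Big\rangle .
\]
Lemmas \ref{lem:DIZ} and \ref{lem:inj} now give the formula. The last assertion follows by induction on $|J|$.
\end{proof}

\section{Gluing}

We now show that a formula of the shape \eqref{eq:main} exists. The argument applies equally to the more general cycles of odd stable graphs considered by Hamilton \cite{H}.

\subsection{Two families of classes}

For $d=(d_1,\dots,d_b)$ put $\deg(h;d)=3h-3+2b+\sum d_i$. A family $c_{h;d}\in\QQ[s]$, with $h\ge0$ and $b\ge1$, is \emph{admissible} if $c_{h;d}$ is symmetric in $d$, homogeneous of degree $\deg(h;d)$, and zero when $\deg(h;d)\le0$. For admissible families $c$ and $w$ we put
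\[
 \hat c=\sum\frac1{b!}\,c_{h;d}\,z_{d_1}\cdots z_{d_b},\qquad
 \hat w=\sum\frac1{b!}\,w_{h;k}\,y_{k_1}\cdots y_{k_b}.
\]
These elements of $\Gamma[[s]]$ determine the families, since $h$ can be read off from the degree.

Let $X(c)$ be the class in brackets in \eqref{eq:main}, where for now $\sigma_k$ is defined by
\begin{equation}\label{eq:sigmac}
 \exp\Big(-\sum\sigma_ku^k\Big)=1-\sum_{d\ge2}c_{0;d}\,u^{d-1}.
\end{equation}
Let $W(w)$ be the chain $\sum_H|\Aut H|^{-1}\prod w_{h;k}\,[C_H(p)]$ in $K_{g,n}$. The sum is over all odd stable graphs, and the product is over all clusters except the plain trivalent ones. For $\hat w=\sum_ks_ky_{k+1}$ this chain is $\sum_\nu s^\nu W_\nu$.

\subsection{The correspondence}

\begin{thm}\label{thm:glue}
The condition that $\Phi(e^{\hat c})$ be a $\QQ[[s]]$-multiple of $e^{\hat w}$ defines a bijection between admissible families $c$ and $w$. For corresponding families, $W(w)$ is a cycle and
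\[
 W(w)=\alpha_*X(c)\qquad\text{in }H_*(K_{g,n};\QQ)[s].
\]
\end{thm}

\begin{proof}
\emph{From $c$ to $w$.}
A \emph{network} is a connected bipartite graph with black and grey vertices and at least one edge. Each vertex has a genus, and each edge has an exponent $d_e$. There are $b\ge0$ numbered outputs on the grey vertices, carrying integers $k_1,\dots,k_b$. The \emph{weight} of a network is the product of the factors $c_{h;d}$ at the black vertices and the factors $V^B_{h;k}$ at the grey vertices, divided by the number of automorphisms. At a grey vertex, $B$ is the set of incident edges and $k$ is given by the outputs there. The \emph{genus} of a network is the sum of its first Betti number and the genera of its vertices.

Let $w_{h;k}$ be the total weight of the networks of genus $h$ with outputs $k$. Proposition \ref{prop:local} and the exponential formula give
\[
 \log\Phi(e^{\hat c})=\hat w+\text{(terms with $b=0$)}.
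\]
At a black vertex of valence $b$ we have $2\deg(h;d)=\sum(2d_i+1)+3(2h-2+b)$. Add these equations and the equations \eqref{eq:hom} for the grey vertices. Since the Euler characteristic is additive, $w_{h;k}$ has degree $\deg(h;k)$. Every network has a black vertex, so this degree is positive when $w_{h;k}\neq0$. Thus $w$ is admissible.

\emph{Bijectivity.}
For $m\ge1$, let $\Gamma(m)$ be the finite dimensional span of the nonconstant monomials $z_{d_1}\cdots z_{d_b}$ with $\deg(h;d)=m$ for some $h\ge0$. Admissibility says that the part $\hat c_m$ of degree $m$ in $s$ has coefficients in $\Gamma(m)$, and likewise for $\hat w_m$. Modulo constants, $\hat w_m$ is $\Phi(\hat c_m)$ plus an expression in $\hat c_1,\dots,\hat c_{m-1}$. Taking $\hat c=\hat c_m$, we see that $\Phi$ modulo constants maps $\Gamma(m)$ to itself. It does so injectively, hence bijectively. So $c$ can be found uniquely from $w$ by induction on $m$.

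\emph{The identity.}
Under $\xi_\Delta$, the class $e^{\sum\sigma_k\kappa_k}$ pulls back to the product of the same classes at the white vertices. By \eqref{eq:sigmac} and Faber's formula \cite[(1.12), (1.13)]{AC},
\[
 e^{\sum\sigma_k\kappa_k}=\sum_m\frac1{m!}\,\pi_*\prod_{j=1}^m\sum_{d\ge2}c_{0;d}\,\psi_j^d ,
\]
where $\pi$ forgets $m$ extra points. By the same formula, $\psi$ classes at the other points may be moved inside $\pi_*$. We record each forgotten point as a black vertex of genus $0$ and valence $1$.

Apply Proposition \ref{prop:shrink} to each white vertex which has legs, with $I$ its legs, $J$ its edges and $F$ the forgotten points. A white vertex without legs contributes the number $V^J_{h;\emptyset}$. After the points are forgotten, $\alpha\xi_\Delta$ factors through the product of the spaces $K_{g(v),I,J\setminus F}$. The induced map leaves the metric ribbon graphs unchanged, and it merges the clusters which are joined through black vertices and white vertices without legs. It preserves the symplectic orientations.

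So $\alpha_*X(c)$ is represented by a cycle, each term of which is an odd stable graph with a network at each cluster other than the plain trivalent ones. The grey vertices are the labelled clusters before merging and the white vertices without legs. The outputs are the vertices of the merged cluster.

Conversely, given such data, delete the black vertices. The connected pieces which remain recover the white vertices and their graphs. We must check that, if the weight is nonzero, each white vertex is still stable after its points $F$ are forgotten. If it has legs, its graph $\bar H$ is stable by \eqref{eq:hom}, and stable graphs exist only for stable types. If it has no legs, it has a point outside $F$, by connectedness. In genus $0$ it has at least three such points, since otherwise $V^J_{0;\emptyset}=0$ for dimension reasons.

These two constructions are inverse to each other and respect automorphisms. Summing over the networks at each cluster gives $W(w)$. The equality holds over $\QQ$ because both sides are rational.
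\end{proof}

\section{The calculation}

From now on $\hat w=\sum_{k\ge1}s_ky_{k+1}$, and $c$ is the family given by Theorem \ref{thm:glue}. Then $\hat c$ is the logarithm of
\[
 D=\Phi^{-1}(e^{\hat w})
\]
with its constant term removed. It remains to compute $D$ and to verify \eqref{eq:sigma} and \eqref{eq:node}.

\subsection{The inverse of $\Phi$}

We use an Airy type integral of the kind which appears in \cite[\S3]{DIZ}. Let $\mathbb E$ be the formal Gaussian average with $\mathbb E\,\xi^{2j}=(2j-1)!!\,(-\la)^{-j}$ and vanishing odd moments. Define $R\colon\QQ((x^{-1}))\to\QQ((\la^{-1}))$ by
\[
 Rf=\mathbb E\big[f(2\la+\xi)\,e^{\xi^3/6}\big].
\]
Up to a constant factor, this is the formal expansion at $x=2\la$ of
\begin{equation}\label{eq:int}
 \la^{1/2}\int f(x)\exp\Big(\frac{x^3}6-\frac{\la x^2}2+\frac{2\la^3}3\Big)dx .
\end{equation}
Explicitly, $Rx^a=\sum_{j\ge0}R_{a,j}\la^{a-3j}$, where
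\[
 R_{a,j}=(-1)^j\,2^{a-2j}\sum_{l=0}^{2j}\binom a{2j-l}\frac{(-1)^l(2j+2l-1)!!}{3^l\,l!}.
\]
Put $\tilde\phi_a=\phi[Rx^a]=\sum_jR_{a,j}\,\phi_{a-3j}$.

\begin{prop}\label{prop:inverse}
We have $\Phi^{-1}\phi[f]=\phi[Rf]\,\Phi^{-1}$. Hence $\Phi^{-1}Q_\mu=\tilde\phi_{\mu_1}\cdots\tilde\phi_{\mu_\ell}1$.
\end{prop}

\begin{proof}
Integration by parts and differentiation in \eqref{eq:int} give
\[
 RL=\la R,\qquad R\,x^2=MR,\qquad M=4\la^2+\la^{-1}-2\partial_\la .
\]
For the form $(\ ,\ )$, multiplication by $\la$ is skew and $M$ is self-adjoint.

We first show that $R$ preserves this form. Since $M$ is self-adjoint, $(Rx^a,Rx^b)$ depends only on $N=a+b$ and the parity of $a$. Call its two values $e_N$ and $o_N$. They vanish for $N<0$, and $e_0=1$, $o_0=-1$. Since $\la$ is skew,
\[
 e_{N+3}+o_{N+3}=-2Ne_N=-2No_N .
\]
So $e_N=o_N$ for $N\ne0$, and by induction both vanish for $N>0$. This proves $(Rf,Rg)=(f,g)$.

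Thus the $\tilde\phi_a$ satisfy the same relations as the $\phi_a$. Also $\tilde\phi_01=1$, and $\tilde\phi_a1=0$ for $a<0$. Therefore the linear map $U$ defined by $UQ_\mu=\tilde\phi_{\mu_1}\cdots\tilde\phi_{\mu_\ell}1$ satisfies $U\phi[f]=\phi[Rf]U$. It is triangular with nonzero diagonal, hence invertible. Since $UA_rU^{-1}$ acts by $\la^r$, it equals $\theta_r+\gamma_r$ for a scalar $\gamma_r$.

To find $\gamma_r$, put $E_1=e^{-y_1}Ee^{y_1}=E+\theta_3/2$. Then $[E_1,A_r]=-2rA_r$, and $E_1$ acts by $x\partial_x+x^3/2=x^2L+1$. So $UE_1U^{-1}$ acts by $M\la+1=4\la^3-2\la\partial_\la$. It is therefore $4\theta_3-2E$ plus a scalar. Consequently
\[
 -2r(\theta_r+\gamma_r)=[4\theta_3-2E,\ \theta_r+\gamma_r]=-2r\theta_r ,
\]
and $\gamma_r=0$. Now $UA_r=\theta_rU$ and $U1=1$, which means that $U=\Phi^{-1}$.
\end{proof}

Expand $e^{\hat w}$ by the Cauchy identity for $Q$-functions. Let $Q_\mu(s)$ denote the value of $Q_\mu$ at $\theta_1=\theta_3=0$ and $\theta_{2k+3}=s_k/2^{k+2}$ for $k\geq1$. We obtain
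\begin{equation}\label{eq:D}
 D=\sum_{\mu\text{ strict}}2^{-\ell(\mu)}\,Q_\mu(s)\;\tilde\phi_{\mu_1}\cdots\tilde\phi_{\mu_{\ell(\mu)}}1 .
\end{equation}
The coefficient $c_{h;d}$ is the part of degree $\deg(h;d)$ of $\partial_{z_{d_1}}\cdots\partial_{z_{d_b}}\log D$ at $z=0$.

\subsection{The $\kappa$ classes and the nodes}

Give the monomial $s^\nu\la^j\theta_{r_1}\cdots\theta_{r_b}$ the \emph{order} $(2|\nu|-j-\sum r_i)/3$. The term of $\hat c$ with indices $(h;d_1,\dots,d_b)$ has order $2h-2+b$. So
\[
 \hat c=\sum_rC_r\theta_r+\frac12\sum_{r,r'}C_{rr'}\theta_r\theta_{r'}+(\text{terms of order}\ge1).
\]
The two displayed sums have orders $-1$ and $0$, and they are the terms with $(h,b)=(0,1)$ and $(0,2)$. Put $C(\la)=\sum C_r\la^r$ and $C^{r}(\la)=\sum_{r'}C_{rr'}\la^{r'}$.

Let $\hat w(x)$ be the result of substituting $x^r$ for $\theta_r$ in $\hat w$. For $a\ge1$ we have $\phi[e^{\hat w(x)}x^{-a}]\,e^{\hat w}=e^{\hat w}\phi_{-a}1=0$. By Proposition \ref{prop:inverse}, $D$ is therefore killed by $\phi[f_a]$, where $f_a=R(e^{\hat w(x)}x^{-a})$. By \eqref{eq:vertex} this means that
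\begin{equation}\label{eq:CT}
 \CT_\la\Big[f_a(\la)\,\exp\Big(2\sum_r\frac{\theta_r\la^{-r}}r\Big)\,
 \frac{D(\theta_1-\la,\theta_3-\la^3,\dots)}{D(\theta_1,\theta_3,\dots)}\Big]=0\qquad(a\ge1).
\end{equation}

Adding $\hat w(x)$ to the phase in \eqref{eq:int} moves the critical point to $x=2\rho(\la)$, with $\rho$ as in Theorem \ref{thm:main}. The critical value $S(\la)$ is an odd power series of order $-1$, and
\[
 S'(\la)=2\la^2-2\rho(\la)^2 .
\]
Since $\rho=\la$ at $s=0$, we may expand the formal integral about the new critical point. The stationary phase expansion is
\[
 f_a=e^{S}\,(2\rho)^{-a}\,\big(A(\la)+\text{terms of order}\ge1\big).
\]
Here $A$ is a power series of order $0$ with constant term $1$, and it does not depend on $a$.

We claim that $C=S$. If not, let $\gamma\la^{2k+3}$ be the nonzero part of $S-C$ of lowest degree $k$ in $s$. Put $\theta=0$ and $a=2k+3$ in \eqref{eq:CT}. The bracket is $(2\la)^{-a}e^{S-C}$ times a series whose terms have order $\ge0$ and which is $1+O(\la^{-3})$ at $s=0$. The monomials $s^\nu\la^a$ with $|\nu|=k$ have order $-1$. So the part of degree $k$ of \eqref{eq:CT} reads $2^{-a}\gamma=0$, a contradiction.

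Since $\theta_{2d+1}=\frac12(2d+1)!!\,z_d$, it follows that $c_{0;d}=-(2d-1)!!\,[\la^{2d}]\rho^2$ for $d\ge2$. By Lagrange inversion, the coefficient of $u^k$ in \eqref{eq:sigmac} is
\[
 (2k+1)!!\,[\la^{2k+2}]\rho^2=\frac{(2k+1)!}{(k+1)!}\,[v^k]\Big(1+\sum_js_jv^j\Big)^{-2k-2}.
\]
The multinomial expansion of the right side is \eqref{eq:sigma}.

Now that $C=S$, the part of lowest order in \eqref{eq:CT} is
\[
 \CT_\la\Big[\rho^{-a}A_1(\la)\exp\sum_r\theta_r\Big(\frac{2\la^{-r}}r-C^{r}(\la)\Big)\Big]=0\qquad(a\ge1),
\]
where $A_1$ is a power series with constant term $1$. Regard this as a residue and use $\rho$ as the coordinate. Setting $\theta=0$ shows that $A_1\,d\la/\la=d\rho/\rho$. The coefficient of $\theta_r$ then says that $2\la^{-r}/r-C^{r}(\la)$ contains no positive powers of $\rho$. This condition determines the series $C^{r}$, which has no constant term.

The logarithm in \eqref{eq:node} is a power series which is odd in each variable. Subtracting it from
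\[
 \sum_r\frac{2\mu^r\la^{-r}}r=\log\frac{\la+\mu}{\la-\mu}
\]
leaves $\log\frac{\rho(\la)+\rho(\mu)}{\rho(\la)-\rho(\mu)}$. As a series in $\mu$, this involves only negative powers of $\rho(\la)$. Hence the logarithm in \eqref{eq:node} equals $\sum_r\mu^rC^{r}(\la)$. Rewriting in the variables $z_d$ gives \eqref{eq:node}. This completes the proof of Theorem \ref{thm:main}.\qed

\subsection{Examples}

Formula \eqref{eq:sigma} gives
\[
 \sigma_1=12s_1,\qquad \sigma_2=120s_2-348s_1^2,\qquad
 \sigma_3=1680s_3-13680s_1s_2+20736s_1^3 .
\]
So on $M_{g,n}$ we have $W_{1,1,1}=288\kappa_1^3-4176\kappa_1\kappa_2+20736\kappa_3$. This is the value predicted in \cite{AC} and confirmed in \cite{IK}.

For the boundary terms, use $2\theta_5=Q_5-Q_{41}+Q_{32}$ and $2\theta_7=Q_7-Q_{61}+Q_{52}-Q_{43}$. Proposition \ref{prop:inverse} gives
\[
 \Phi^{-1}y_2=12z_2-\tfrac12z_0^2,\qquad \Phi^{-1}y_3=120z_3-6z_0z_1+\tfrac54z_0 .
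\]
Therefore, for all $g$ and $n$,
\[
 W_1=\alpha_*(12\kappa_1-\delta),\qquad
 W_2=\alpha_*\big(120\kappa_2-6\,\delta[\psi+\psi']+\tfrac54\,\varepsilon\big).
\]
Here $\delta[\psi+\psi']$ is the boundary divisor weighted by the sum of the two cotangent classes at the node. The class $\varepsilon$ is the push-forward of $[\Mbar_{g-1,n+1}]$ under attaching a fixed elliptic tail.

As a check, no graph of type $(g,n)=(1,2)$ has a vertex of valence $7$, so $W_2$ must vanish there. On $\Mbar_{1,2}$ the formula gives $120\cdot\frac1{24}-6\cdot\frac{25}{24}+\frac54=0$.

\end{document}
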